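# Expanding configurations of Euler vortices with arbitrary monotone profiles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every self-similarly expanding configuration of point vortices is followed for all future time by a solution of the planar Euler equations whose vortex cores have a fixed small size. The number of vortices is arbitrary, and no stability of the configuration is assumed. Each core converges to a prescribed bounded, compactly supported, monotone radial profile. Smooth profiles give smooth solutions, and discs give smooth vortex patches. In both cases the convergence holds in every $C^k$ norm at the rate $1/t$, which in general cannot be improved.

## 1. Introduction

We identify $\mathbb R^2$ with $\mathbb C$ and consider Yudovich solutions [MB] of
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi=(\partial_2\psi,-\partial_1\psi),\qquad \psi=G*\omega,\qquad G=-\tfrac1{2\pi}\log|x|.$$
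The point-vortex system with circulations $m_1,\dots,m_N\ne0$, $N\ge3$, is
$$\dot\xi=F^0(\xi),\qquad \overline{F^0_j(\xi)}=\frac1{2\pi i}\sum_{k\ne j}\frac{m_k}{\xi_j-\xi_k}.\tag{1.1}$$
An *expanding configuration* is a vector $a\in\mathbb C^N$ with distinct entries such that $F^0(a)=(\frac12+i\lambda)a$ for some real $\lambda$. It gives the solution $t^{1/2+i\lambda}a$. See [Ar, NS, ON] for examples.

### Previous results

On bounded time intervals, (1.1) was justified by Marchioro and Pulvirenti [MP]. Dávila, del Pino, Musso and Wei [DDMW] obtained a precise description of the cores. Meyer [Me] proved confinement of nearly circular vortices of size $\varepsilon$ up to times of order $\varepsilon^{-1}|\log\varepsilon|^{-1/2}$, provided they stay separated. For expanding configurations and infinite time, the best results I know are the following two.

* Zbarsky [Z] treats generic expanding triples and arbitrary bounded blobs of one sign. The supports are allowed to grow like $t^{1/4+\sigma}$, and no asymptotic shape is obtained.
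* Dávila, del Pino, Musso and Parmeshwar [DDMP], building on their work on vortex pairs [DDMP'], construct solutions near expanding triples with supports of radius $3\varepsilon$. The profile is a multiple of $\Gamma_+^\gamma$, where $\Delta\Gamma+\Gamma_+^\gamma=0$ and $\gamma\ge19$. The vorticity is continuous. The rescaled error is $O(\varepsilon^{1-\sigma}t^{-1/2+\sigma})$ in $L^\infty$ and $O(\varepsilon^2/t)$ in $L^2$. The centres deviate from the point vortices by $O(\varepsilon^{4-\sigma}t^{-3/2})$. The authors remark that their method extends to the four- and five-vortex examples of [NS].

### The result

A *profile* is a bounded, right-continuous, monotone function $W\not\equiv0$ on $[0,\infty)$ that vanishes on $[1,\infty)$. We also regard it as a radial function on $\mathbb R^2$.

A collision-free solution $\xi$ of (1.1) on $[1,\infty)$ is *asymptotically self-similar* if
$$\xi(t)=\sqrt t\,e^{i\alpha(t)}a(t),\qquad a(t)\to a,\qquad t\dot\alpha(t)\to\lambda,$$
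with $\alpha\in C^1$ and $(a,\lambda)$ as above. Let $M=DF^0(a)-i\lambda$, a real-linear map of $\mathbb C^N$. Call $\beta\in(0,\frac32]$ *admissible* if no eigenvalue of $M$ has real part $-\beta$. All but finitely many $\beta$ are admissible. For $N=3$ the value $\beta=\frac32$ always is (Lemma 3.2).

**Theorem 1.** *Let $\xi$ be asymptotically self-similar, let $\beta$ be admissible, and let $W_1,\dots,W_N$ be any profiles with $\int_{\mathbb R^2}W_j=m_j$. For all small $\varepsilon>0$ there is a solution of the Euler equations on $[1,\infty)$,*
$$\omega(x,t)=\sum_{j=1}^N\varepsilon^{-2}\,w_j\Big(\frac{x-z_j(t)}\varepsilon,t\Big),\tag{1.2}$$
*with the following properties. The constants are independent of $\varepsilon$ and $t$.*

**(a)** $|z-\xi|+t|\dot z-\dot\xi|\le C\varepsilon^4t^{-\beta}$.

**(b)** *Each $w_j(\cdot,t)$ is a rearrangement of $W_j$. With $\delta=C\varepsilon^2/t$,*
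$$|W_j|(|y|+\delta)\le|w_j(y,t)|\le|W_j|\big((|y|-\delta)_+\big)\quad\text{for a.e. }y.$$
*In particular $w_j$ is supported in $|y|\le1+\delta$. If $W_j$ is continuous, so is $w_j$. If $W_j$ is Lipschitz, then $\|w_j-W_j\|_\infty\le C\varepsilon^2/t$.*

**(c)** *If $W_j\in C^\infty(\mathbb R^2)$, then $\|w_j-W_j\|_{C^k}\le C_k\varepsilon^2/t$ for every $k$.*

**(d)** *If $W_j$ is a multiple of $1_{[0,r_j)}$, then $w_j$ is a patch with boundary $\{R_j(\theta,t)e^{i\theta}\}$, and $\|R_j-r_j\|_{C^k}\le C_k\varepsilon^2/t$ for every $k$.*

Take $N=3$ and $W_j$ proportional to $\Gamma_+^\gamma$. After a rescaling and a shift of time, Theorem 1 contains the main theorem of [DDMP]. It allows every $\gamma>1$, improves the uniform error to $\varepsilon^2/t$, and removes the loss $\varepsilon^{-\sigma}$ for the centres.

The main novelties are arbitrary expanding configurations, arbitrary monotone profiles, and the smooth solutions and smooth patches of (c) and (d). Section 7 shows that the rate $1/t$ is optimal. Like [DDMP], and unlike [Z], the theorem concerns specially constructed data.

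### Method

We construct the level curves of the vorticity to all orders in the inverse distance between the vortices. This requires no regularity of the profiles. We then solve backwards from a large time and control the difference by a nonlinear relative energy $\mathcal H$. It satisfies $|\dot{\mathcal H}|\le C\mathcal H/t+O(t^{-\infty})$, and the rapid decay of the source makes the size of $C$ irrelevant.

Solving backwards from infinity goes back to multi-soliton constructions [Mer, Mar] and is also used in [DDMP]. Higher-order expansions of interacting vortices appear in [G, DG]. The energy is a form of Arnold's, studied for circular vortices in [WP, GS].

## 2. An approximate solution of infinite order

In this section the cores have size one. We write $B_r=\{|y|<r\}$, $y=re^{i\theta}$, $y'=r'e^{i\theta'}$, $r_<=\min(r,r')$ and $r_>=\max(r,r')$. We use $d\psi=\operatorname{Im}(\bar u\,dx)$ and
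$$G(y-y')=-\frac1{2\pi}\log r_>+\frac1{4\pi}\sum_{n\ne0}\frac1{|n|}\Big(\frac{r_<}{r_>}\Big)^{|n|}e^{in(\theta-\theta')}.\tag{2.1}$$

### 2.1. One deformed vortex

A profile can be written as $W=s\int 1_{B_r}\,d\mu(r)$, where $s=\pm1$ and $\mu$ is a finite positive measure on $(0,1]$. Put
$$\Omega(r)=\frac12\int\min\Big(1,\frac{r'^2}{r^2}\Big)d\mu(r'),\qquad h(r)=\int_0^r\Omega(r')\,r'\,dr'.$$
The vortex $W$ has angular velocity $s\Omega$ and stream function $\text{const}-sh$. The function $\Omega$ is continuous, positive and nonincreasing on $[0,2]$, and $|r\Omega'|\le2\Omega$.

On $B_2$ define the Banach algebras
$$\mathcal B^k=\{p:\partial_\theta^lp\in L^\infty\text{ for }l\le k\},\qquad \mathcal A^k=\{p\in\mathcal B^k:r\partial_rp\in\mathcal B^k\}.$$
Let $\mathcal A=\bigcap_k\mathcal A^k$. Let $\mathcal A_0$ consist of the real elements of $\mathcal A$ with zero mean on each circle $|y|=r$. For real $p$ small in $\mathcal A^1$, set
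$$\gamma_p(y)=y\sqrt{1+2p(y)},\qquad \omega_p=W\circ\gamma_p^{-1}=s\int1_{\gamma_p(B_r)}\,d\mu(r).$$
The map $\gamma_p$ preserves rays and has Jacobian $J=1+2p+r\partial_rp$. Also $\operatorname{Lip}(\gamma_p-\mathrm{id})\le C\|p\|_{\mathcal A^1}$. If $p\in\mathcal A_0$, then $|\gamma_p(B_r)|=\pi r^2$, so $\omega_p$ is a rearrangement of $W$.

Let $\psi_p$ and $u_p$ be the stream function and velocity of $\omega_p$, and define
$$\mathcal S(p)=r^{-2}\big[\psi_p\circ\gamma_p-\psi_p(0)-\nabla\psi_p(0)\cdot\gamma_p\big].$$
The map $\mathcal S$ commutes with rotations, and $r^2\mathcal S(0)=-sh$.

**Lemma 2.1.** *There is $c>0$ such that, for every $k$, the map $\mathcal S$ is smooth from $\{p\in\mathcal A^{k+1}:\|p\|_{\mathcal A^1}<c\}$ to $\mathcal A^k$. The operator $\Lambda=-sD\mathcal S(0)$ is an automorphism of $\mathcal A_0$ that preserves angular Fourier modes.*

*Proof.* **Smoothness.** Write $\gamma=\gamma_p$ and $\kappa(x)=\bar x/x$. By Stokes' formula,
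$$\bar u_p(x)=\frac s{4\pi}\iint\kappa(\gamma(y')-x)\,\partial_\theta\gamma(y')\,d\theta'\,d\mu(r').\tag{2.2}$$
Put $\theta'=\theta+\vartheta$. For fixed $(r,r',\vartheta)$ with $y\ne y'$, consider the functions of $\theta$
$$g_1=\frac{\gamma(y)}r,\quad g_2=\frac{\gamma(y')}{r'},\quad g_3=\frac{\gamma(y')-\gamma(y)}{|y'-y|},\quad g_4=\frac{\partial_\theta\gamma(y')}{r'}.$$
The distance $|y'-y|$ does not depend on $\theta$, and $\partial_\theta^l\gamma$ is Lipschitz on $B_2$ for $l\le k$. Hence each $g_i\in W^{k,\infty}(\mathbb T)$ is the image of $\sqrt{1+2p}\in\mathcal A^{k+1}$ under a linear map that is bounded uniformly in $(r,r',\vartheta)$. For small $c$ we also have $|g_1|,|g_2|,|g_3|\in[\frac12,2]$.

By (2.2), the function $U=r^{-1}(\bar u_p\circ\gamma-\bar u_p(0))$ equals $\frac s{4\pi}\iint I\,d\vartheta\,d\mu(r')$, where
$$I=\frac{r'}r\big(\kappa(g_3)-\kappa(g_2)\big)g_4\quad(r'\le8r),\qquad I=-g_4\int_0^1D\kappa\Big(g_2-\tau\frac r{r'}g_1\Big)[g_1]\,d\tau\quad(r'>8r).$$
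In both cases $I\in W^{k,\infty}(\mathbb T)$ depends smoothly on $p$, with bounds uniform in $(r,r',\vartheta)$. So $p\mapsto U\in\mathcal B^k$ is smooth. Finally $\partial_r(r^2\mathcal S)=r\operatorname{Im}(U\partial_r\gamma)$, and $g\mapsto r^{-2}\int_0^rg\,r'dr'$ is bounded from $\mathcal B^k$ to $\mathcal A^k$.

**Invertibility.** Differentiating at $0$ in a direction $p\in\mathcal A_0$ gives
$$r^2\Lambda p=\Omega r^2p-\iint\big[G(y-y')-y\cdot\nabla G(-y')\big]\,r'^2p(y')\,d\theta'd\mu(r').\tag{2.3}$$
By (2.1), the Fourier coefficients satisfy $(\Lambda p)_n=\Omega p_n-\int K_n(r,r')p_n(r')\,d\mu(r')$, with
$$K_n=\frac1{2|n|}\Big(\frac{r_<}{r_>}\Big)^{|n|}\frac{r'^2}{r^2}\quad(|n|\ge2),\qquad K_{\pm1}=-\frac12\Big(\frac{r'}r-\frac{r'^3}{r^3}\Big)1_{r'<r}.$$
For $|n|\ge2$ we have $\int K_n\,d\mu\le\Omega/|n|$. For $|n|=1$ the kernel $K_n/\Omega$ is a bounded Volterra kernel, and its $l$-th iterate has operator norm at most $C^l/l!$.

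A Neumann series therefore inverts each mode on bounded continuous functions of $r$, uniformly in $n$. Since $|r\partial_rK_n|\le C$, the equation then bounds $r\partial_rp_n$ in terms of $(\Lambda p)_n$ and $r\partial_r(\Lambda p)_n$. Summing the rapidly convergent Fourier series gives a continuous inverse on $\mathcal A_0$. ∎

On functions with zero angular mean we use
$$\partial_\theta^{-1}g(y)=\frac1{2\pi}\int_0^{2\pi}\vartheta\,g(e^{i\vartheta}y)\,d\vartheta.$$
This operator preserves both $\mathcal A_0$ and smoothness on $\bar B_2$.

### 2.2. Several vortices

A subscript $j$ now refers to the profile $W_j$. Write configurations as $Z=\hat Z/\eta$, where $\eta=1/|Z|$ and $\hat Z$ lies in the set $\Sigma$ of unit vectors with distinct entries.

The symbol $O_n$ denotes $\eta^n$ times a smooth function of $(\eta,\hat Z)$, defined near $\{0\}\times\Sigma$ in $[0,\infty)\times\Sigma$. Its values may lie in a Fréchet space such as $\mathcal A$. Put $O_\infty=\bigcap_nO_n$. Differentiation in $Z$ maps $O_n$ to $O_{n+1}$.

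For $p\in\mathcal A_0^N$ put $\gamma_j=\gamma_{p_j}$ and
$$\omega^*=\sum_j\omega^*_j,\qquad\omega_j^*(x)=\omega_{p_j}(x-Z_j),\qquad F_j(Z,p)=u^*(Z_j),$$
where $u^*=\nabla^\perp\psi^*$ is the velocity of $\omega^*$. The relative stream function
$$\Psi_j(x)=\psi^*(Z_j+x)-\psi^*(Z_j)-\nabla\psi^*(Z_j)\cdot x$$
satisfies $\Psi_j\circ\gamma_j=r^2(\mathcal S_j(p_j)+\mathcal T_j(Z,p))$. By Taylor's formula, the contribution of the other vortices is
$$\mathcal T_j=\eta^2(1+2p_j)\sum_{k\ne j}\int_0^1\!\!\int(1-\tau)\,D^2G\big(\hat Z_j-\hat Z_k+\eta(\tau\gamma_j-\gamma_k(y'))\big)[e^{i\theta},e^{i\theta}]\,(W_kJ_k)(y')\,dy'd\tau.$$
Thus $\eta^{-2}\mathcal T_j$ is smooth in $(\eta,\hat Z,p)$ up to $\eta=0$. Since $\int W_kJ_k=m_k$, for $p\in O_2$ we get
$$\mathcal T_j(Z,p)=(1+2p_j)\,\mathcal T_j(Z,0)+O_5.\tag{2.4}$$
Similarly, $F_j-u_{p_j}(0)$ is $\eta$ times a smooth function of $(\eta,\hat Z,p)$. So $F\in O_1$ when $p\in O_2$.

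For a function $p=p(Z)$ define the error
$$E_j(p)=D_Zp_j\,[F(Z,p)]-\partial_\theta\big(\mathcal S_j(p_j)+\mathcal T_j(Z,p)\big)\in\mathcal A_0.$$
To see its meaning, let $\dot Z=F(Z,p(Z))$ and put $\varrho_j(x,t)=|\gamma_j^{-1}(x-Z_j)|$. This is a Lipschitz function on $Z_j+\gamma_j(B_2)$, and $\omega_j^*=W_j(\varrho_j)$.

Use the coordinates $Q=\frac12|x-Z_j|^2$ and $\theta=\arg(x-Z_j)$. The field $u^*$ moves points according to $\dot Q=\partial_\theta\Psi_j$ and $\dot\theta=-\partial_Q\Psi_j$. The curve $\varrho_j=r$ is the graph $Q=\frac12r^2+r^2p_j$. Differentiating this relation gives, almost everywhere,
$$(\partial_t+u^*\cdot\nabla)\varrho_j=-rE_j/J_j\qquad\text{at }x=Z_j+\gamma_j(y).\tag{2.5}$$
Applying the transport formula to each domain $\{\varrho_j<r\}$ gives
$$\partial_t\omega_j^*+\operatorname{div}(u^*\omega_j^*)=\nu_j,\qquad\langle\nu_j,\varphi\rangle=s_j\iint\varphi(Z_j+\gamma_j)\,r^2E_j\,d\theta\,d\mu_j.\tag{2.6}$$

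**Proposition 2.2.** *There is $p\in O_2$, with values in $\mathcal A_0^N$, such that*
$$E(p)\in O_\infty,\qquad \mathcal S_j(p_j)-\mathcal S_j(0)+\mathcal T_j(Z,p)\in O_4,\qquad F(Z,p)-F^0(Z)\in O_5.\tag{2.7}$$
*For each $j$ with $W_j\in C^\infty(\mathbb R^2)$ we may also require that $\gamma_j(B_r)=\Phi_j(B_r)$ for all $r\le2$. Here $\Phi_j$ is an area-preserving diffeomorphism with $\Phi_j-\mathrm{id}\in O_2$ in $C^\infty$.*

*Proof.* **Step 1: iteration.** We have $E(0)\in O_2$. If $p\in O_2$ and $p'\in O_n$ with $n\ge2$, the smoothness properties above give
$$E_j(p+p')=E_j(p)+s_j\partial_\theta\Lambda_jp_j'+O_{n+2}.$$
Suppose $E(p)=\eta^ne(\hat Z)+O_{n+1}$, and put $\tilde p_j=-s_j\Lambda_j^{-1}\partial_\theta^{-1}e_j$. Any correction of the form $\eta^n\tilde p+O_{n+1}$ makes the error $O_{n+1}$. Induction and Borel's lemma give $p\in O_2$ with $E(p)\in O_\infty$.

**Step 2: smooth profiles.** For smooth $W_j$ we choose the corrections in a special way. Let $\mathcal X$ be the space of real $\chi\in C^\infty(\bar B_2)$ with $\chi=O(|y|^2)$. Extend such functions to $C_c^\infty(B_3)$ by a fixed continuous linear operator, and let $\Phi_\chi$ be the time-one map of $\nabla^\perp\chi$.

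For small $\chi$, the function $\Phi_\chi(re^{i\theta})/r$ is smooth on $[0,2]\times\mathbb T$ and $C^1$-close to $e^{i\theta}$. By the implicit function theorem, $\Phi_\chi(B_r)=\gamma_{p[\chi]}(B_r)$ for some $p[\chi]\in\mathcal A_0$ depending smoothly on $\chi$. The derivative of $p[\cdot]$ at $0$ is $r^{-2}\partial_\theta$.

Assume inductively that $p_j=p[\chi_j]$ with $\chi_j\in O_2$ in $\mathcal X$. Then $\varrho_j^2$ and $u^*$ are smooth functions of $(\eta,\hat Z,x-Z_j)$. So is $(\partial_t+u^*\cdot\nabla)\varrho_j^2/2$. By (2.5), its pull-back by $Z_j+\Phi_{\chi_j}$ is $O(\eta^n)$ on $\bar B_2$, with leading coefficient $-r^2e_j$. Hence $r^2e_j\in\mathcal X$, smoothly in $\hat Z$.

By (2.3), the bounded function $g=r^2\tilde p_j$ satisfies
$$\Omega_jg=G*\big(r^{-1}|W_j'|\,g\big)+\text{a smooth function}.$$
Here $\Omega_j$ is smooth and positive, and $r^{-1}|W_j'|=-s_jW_j'/r$ is smooth with support in $\bar B_1$. Elliptic regularity gives $g\in\mathcal X$, smoothly in $\hat Z$.

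We replace $\chi_j$ by $\chi_j+\eta^n\partial_\theta^{-1}g$. This changes $p_j$ by $\eta^n\tilde p_j+O_{n+1}$, as required. At the end we apply Borel's lemma to $\chi_j$ instead of $p_j$.

**Step 3: the first terms.** The stream function of the other vortices is harmonic near $Z_j$. So $\mathcal T_j(Z,0)$ contains only modes $|n|\ge2$, and its $\eta^2$ coefficient contains only the modes $\pm2$. The same holds for $p_j^{(1)}=s_j\Lambda_j^{-1}\mathcal T_j(Z,0)$. Put
$$\mathcal R_j=\mathcal S_j(p_j)-\mathcal S_j(0)+s_j\Lambda_jp_j+\mathcal T_j(Z,p)-\mathcal T_j(Z,0)\in O_4.$$
The condition $E(p)\in O_\infty$ reads
$$s_j\partial_\theta\Lambda_j(p_j-p_j^{(1)})=\partial_\theta\mathcal R_j-D_Zp_j[F]+O_\infty.$$
Hence $p-p^{(1)}\in O_4$, which gives the second claim in (2.7).

It follows that the $\eta^2$ coefficient of $p_j$ is $\pi$-periodic in $\theta$. By (2.4) and the rotational equivariance of $\mathcal S_j$, so is the $\eta^4$ coefficient of the right-hand side above. Thus the modes $\pm1$ of $p_j$ are in $O_5$. The same is true for $p_j^2$, and hence for every real power of $1+2p_j$.

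Now use the formulas
$$u_{p}(0)=\frac s{2\pi i}\iint r\sqrt{1+2p}\;e^{i\theta}d\theta\,d\mu,\qquad\int x^n\omega_p=\frac s{n+2}\iint r^{n+2}(1+2p)^{1+n/2}e^{in\theta}d\theta\,d\mu.$$
They show that $u_{p_j}(0)$ and the moments with $n=1$ are in $O_5$. The moments with $n\ge2$ are in $O_2$. The last claim in (2.7) follows from the multipole expansion
$$\overline{F_j}=\overline{u_{p_j}(0)}+\frac1{2\pi i}\sum_{k\ne j}\sum_{n=0}^3\frac{\int x^n\omega_{p_k}}{(Z_j-Z_k)^{n+1}}+O_5.\qquad∎$$

We fix this $p$ from now on, and write $F(Z)=F(Z,p(Z))$.

## 3. The centres

The linearization of (1.1) at $\xi$ has growing solutions, such as $i\xi(t)$. We handle it by a spectral splitting.

**Lemma 3.1.** *For small $\varepsilon$, the equation $\dot z=\varepsilon^{-1}F(z/\varepsilon)$ has a solution on $[1,\infty)$ that satisfies Theorem 1(a).*

*Proof.* By (2.7) the equation is $\dot z=F^0(z)+R_\varepsilon(z)$, where $|R_\varepsilon|+|z||DR_\varepsilon|\le C\varepsilon^4|z|^{-5}$ near the trajectory $\xi$. Put $z=\xi+e^{i\alpha}\zeta(\tau)$ with $\tau=\log t$. Since $F^0(cz)=\bar c^{-1}F^0(z)$, we obtain
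$$\zeta'=M(\tau)\zeta+\mathcal N(\tau,\zeta),\qquad M(\tau)=DF^0(a(t))-it\dot\alpha(t)\longrightarrow M.$$
For small $\zeta$ we have $|\mathcal N|\le C(|\zeta|^2+\varepsilon^4e^{-3\tau/2})$ and $|D_\zeta\mathcal N|\le C(|\zeta|+\varepsilon^4)$.

Let $\Pi$ be the spectral projection of $M$ for the eigenvalues with real part less than $-\beta$. In the norm $\sup_{\tau\ge\tau_0}e^{\beta\tau}|g(\tau)|$, the operator $\partial_\tau-M$ has the right inverse
$$g\mapsto\int_{\tau_0}^\tau e^{(\tau-\tau')M}\Pi g(\tau')\,d\tau'-\int_\tau^\infty e^{(\tau-\tau')M}(1-\Pi)g(\tau')\,d\tau'.$$
It is bounded independently of $\tau_0$, because $\beta$ is admissible.

For large $\tau_0$, a Neumann series gives a bounded right inverse of $\partial_\tau-M(\tau)$. We extend it to $[0,\infty)$ by solving the linear equation on $[0,\tau_0]$. The contraction principle now yields a solution with $|\zeta|+|\zeta'|\le C\varepsilon^4e^{-\beta\tau}$. ∎

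**Lemma 3.2.** *If $N=3$, the eigenvalues of $M$ are $\frac12,\frac12,-\frac12,-\frac12,i\lambda,-i\lambda$.*

*Proof.* On the invariant plane $\mathbb C(1,1,1)$, the map $M$ acts as $-i\lambda$. This gives the eigenvalues $\pm i\lambda$.

The function $H=\sum_{j<k}m_jm_k\log|z_j-z_k|$ is conserved along $t^{1/2+i\lambda}a$. So $\sum_{j<k}m_jm_k=0$, and $H$ is invariant under rotations and dilations. It is therefore a first integral of the field $F^0(z)-(\frac12+i\lambda)z$. This field vanishes at $a$, with linearization $M-\frac12$.

Thus $dH(a)$ is a left null vector of $M-\frac12$, and it is nonzero because $F^0(a)\ne0$. It annihilates the right null vector $ia$. So the eigenvalue $\frac12$ has algebraic multiplicity at least two.

Finally, $M$ is infinitesimally symplectic for the form $\sum_j m_j\,d\operatorname{Re}z_j\wedge d\operatorname{Im}z_j$. Hence $-\frac12$ has the same multiplicity. This accounts for all six eigenvalues. ∎

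In Sections 5 and 6 we use the rescaled trajectory
$$Z(t)=\varepsilon^{-1}z(\varepsilon^2t),\qquad t\ge t_0:=\varepsilon^{-2}.$$
It solves $\dot Z=F(Z)$. Both $|Z|$ and the distances $|Z_j-Z_k|$ are comparable to $\sqrt t$, uniformly in $\varepsilon$. So a quantity in $O_n$ is $O(t^{-n/2})$ along $Z$.

The Euler equations are invariant under $\omega\mapsto\varepsilon^{-2}\omega(x/\varepsilon,t/\varepsilon^2)$. It therefore suffices to prove (b)–(d) on $[t_0,\infty)$ for large $t_0$, with cores of size one, centres $Z_j$, and $1/t$ in place of $\varepsilon^2/t$.

## 4. A coercivity estimate

For compactly supported $f$ of mean zero, let
$$\|f\|_{-1}^2=\iint G(x-x')f(x)f(x')=\sup_{\|\nabla\varphi\|_2\le1}\langle f,\varphi\rangle^2.$$

**Lemma 4.1.** *Fix a profile. There are $\delta_0\in(0,\frac14)$ and $c_1,C>0$ with the following property. Let $p\in\mathcal A_0$ with $\|p\|_{\mathcal A^1}\le\delta_0$, and put $\varrho=|\gamma_p^{-1}|$. Let $(A_r)_{0<r\le1}$ be an increasing family of sets with*
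$$|A_r|=\pi r^2,\qquad\{\varrho<r-\delta_0\}\subset A_r\subset\{\varrho<r+\delta_0\}.$$
*Put $f=\int(1_{A_r}-1_{\{\varrho<r\}})\,d\mu(r)$ and $\mathcal D=\int h(\varrho)f$. Then*
$$\int_{\mathbb T}\Big(\int_0^\infty|f(Re^{i\theta})|\,R\,dR\Big)^2d\theta\le C\mathcal D,\tag{4.1}$$
$$\tfrac12\|f\|_{-1}^2\le(1-c_1)\mathcal D+\Big|\int xf\Big|^2.\tag{4.2}$$

*Proof.* Below, $o(1)$ denotes quantities that tend to zero uniformly as $\delta_0\to0$.

**Step 1: a lower bound for $\mathcal D$.** Define
$$\sigma_r=\frac J{\|J\|_\infty}\big(1_{A_r}\circ\gamma_p-1_{B_r}\big),\qquad\tilde f=\int\sigma_r\,d\mu(r).$$
Then $\int\sigma_r=0$ and $0\le1_{B_r}+\sigma_r\le1$, and $\sigma_r$ is supported in $||y|-r|\le\delta_0$. Consequently
$$d_r:=\int h(|y|)\,\sigma_r=\int|h(|y|)-h(r)|\,|\sigma_r|,\qquad\int d_r\,d\mu=\frac{\mathcal D}{\|J\|_\infty}\le\mathcal D.$$
Let $g^\pm(r,\theta)=\int(\sigma_r)_\pm(Re^{i\theta})\,R\,dR$ and $g=g^+-g^-$. Then $g$ has zero mean in $\theta$.

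By the uniform continuity of $\Omega$, on the support of $\sigma_r$ we have
$$|h(R)-h(r)|\ge(1-o(1))\,\Omega(r)\,|R^2-r^2|/2.$$
Each of $(\sigma_r)_\pm$ is at most $1$ and lives on one side of $R=r$. The bathtub principle in the variable $R^2/2$ therefore gives
$$d_r\ge\frac{1-o(1)}2\,\Omega(r)\int_{\mathbb T}\big((g^+)^2+(g^-)^2\big)\,d\theta.\tag{4.3}$$
Since $\gamma_p$ preserves rays, the inner integral in (4.1) is at most $\|J\|_\infty\int(g^++g^-)\,d\mu$. So (4.1) follows by Cauchy–Schwarz.

**Step 2: replacement by single layers.** Let $\ell_r$ be the measure $g(r,\theta)\,d\theta$ on $\partial B_r$, and let $\ell=\int\ell_r\,d\mu$. We claim that
$$\|\sigma_r-\ell_r\|_{-1}^2\le C\min(1,\delta_0/r)\,d_r.\tag{4.4}$$
If $r\ge2\delta_0$, then
$$|\langle\sigma_r-\ell_r,\varphi\rangle|\le\int_{\mathbb T}(g^++g^-)\int_{r-\delta_0}^{r+\delta_0}|\partial_R\varphi|\,dR\,d\theta\le Cd_r^{1/2}\Big(\log\frac{r+\delta_0}{r-\delta_0}\Big)^{1/2}\|\nabla\varphi\|_2.$$

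If $r<2\delta_0$, we bound the two terms separately. By (2.1) and (4.3), $\|\ell_r\|_{-1}^2\le Cd_r$.

For $\sigma_r$ we use Riesz's rearrangement inequality and the bathtub principle [LL, Theorems 3.7 and 1.14]. Together they show that $1_{B_r}$ maximizes $\iint G(x-x')\chi(x)\chi(x')$ among compactly supported $\chi$ with $0\le\chi\le1$ and $\int\chi=\pi r^2$. Taking $\chi=1_{B_r}+\sigma_r$ gives
$$\|\sigma_r\|_{-1}^2\le-2\int\sigma_r\;G*1_{B_r}\le\frac12\int\big||y|^2-r^2\big|\,|\sigma_r|\le Cd_r.$$
This proves (4.4). By Cauchy–Schwarz and dominated convergence,
$$\|\tilde f-\ell\|_{-1}\le o(1)\,\mathcal D^{1/2}.\tag{4.5}$$

**Step 3: a spectral gap.** For $b\in L^2(\mu)$, expanding the square and using the definition of $\Omega$ gives
$$\int\Omega|b|^2d\mu-\frac12\iint\frac{r_<}{r_>}\,b(r)\overline{b(r')}\,d\mu\,d\mu=\frac14\iint\frac{|r'b(r)-rb(r')|^2}{r_>^2}\,d\mu\,d\mu.\tag{4.6}$$
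The right side is nonnegative. Since $r_>\le1$, it is also at least $\Omega(1)\int|b|^2d\mu-\frac12|\int rb\,d\mu|^2$.

Let $g_n(r)$ be the Fourier coefficients of $g$. By (2.1),
$$\|\ell\|_{-1}^2=2\pi\sum_{n\ne0}\frac1{2|n|}\iint\Big(\frac{r_<}{r_>}\Big)^{|n|}g_n(r)\overline{g_n(r')}\,d\mu\,d\mu.$$
Apply (4.6) with $b=|g_n|$ for $|n|\ge2$, and with $b=g_n$ for $|n|=1$. With $c_2=\min(\frac12,\Omega(1)/\Omega(0))$, we obtain
$$\|\ell\|_{-1}^2\le(1-c_2)\iint\Omega g^2\,d\theta\,d\mu+\frac1{2\pi}\Big|\int y\,d\ell\Big|^2.\tag{4.7}$$

**Step 4: conclusion.** Extend $p$ to $r\ge2$ as a function independent of $r$. Then $\gamma_p$ is a $(1+o(1))$-bi-Lipschitz map of the plane, so $\|f\|_{-1}\le(1+o(1))\|\tilde f\|_{-1}$ by duality.

By (4.3) we have $|\int xf|\le C\mathcal D^{1/2}$ and $|\int y\,d\ell-\int xf|\le o(1)\mathcal D^{1/2}$. Combining these bounds with (4.3), (4.5) and (4.7) gives
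$$\tfrac12\|f\|_{-1}^2\le(1-c_2+o(1))\,\mathcal D+\frac1{4\pi}\Big|\int xf\Big|^2.$$
For small $\delta_0$ this is (4.2) with $c_1=c_2/2$. ∎

## 5. The exact solution

Let $\omega^*$ be the approximate solution along $Z(t)$. For $T>t_0$, let $\omega=\omega^T$ be the Yudovich solution with $\omega(T)=\omega^*(T)$. Let $\omega_j(t)$ and $A_{j,r}(t)$ be the images of $\omega_j^*(T)$ and $\{\varrho_j(T)<r\}$ under its flow. Set
$$f_j=\omega_j-\omega_j^*,\qquad\phi_j=G*f_j,\qquad v_j=\nabla^\perp\phi_j,\qquad v=\sum_jv_j=u-u^*,\qquad v^j=v-v_j.$$
All constants below are independent of $t_0$ and $T$. We write $O(t^{-\infty})$ for a quantity bounded by $C_nt^{-n}$ for every $n$.

**Proposition 5.1.** *If $t_0$ is large, then $\sum_j\|f_j\|_1+\|v\|_\infty=O(t^{-\infty})$ on $[t_0,T]$.*

*Proof.* Let $[t_1,T]\subset[t_0,T]$ be the maximal interval on which $\|v\|_\infty\le t^{-2}$. We work on this interval.

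**Step 1: trapping.** By (2.5) and (2.7),
$$\Big|\frac d{dt}\varrho_j\Big|\le2\|v\|_\infty+O(t^{-\infty})\le Ct^{-2}$$
along fluid trajectories, as long as $\varrho_j<2$. This holds for almost every trajectory because the flow preserves measure, and then for all trajectories by continuity. Hence, for $r\le1$,
$$\{\varrho_j<r-C/t\}\subset A_{j,r}(t)\subset\{\varrho_j<r+C/t\}.\tag{5.1}$$
For large $t_0$, Lemma 4.1 therefore applies to $s_jf_j(Z_j+\cdot)$. Define
$$\mathcal D_j=s_j\int h_j(\varrho_j)f_j,\qquad\mathcal Q_j=\tfrac12\|f_j\|_{-1}^2,\qquad P_j=\int xf_j,\qquad\mathcal H=\sum_j\big(\mathcal D_j-\mathcal Q_j+|P_j|^2\big).$$
The lemma gives
$$\mathcal D_j+\|f_j\|_1^2+|P_j|^2\le C\mathcal H.\tag{5.2}$$
Each $f_k$ has mean zero, so
$$|v^j|\le C\mathcal H^{1/2}/t\quad\text{on }Z_j+B_3.\tag{5.3}$$

**Step 2: the energy identity.** The integral $\int h_j(\varrho_j)\omega_j^*$ is constant in time. The field $\omega_j^*\nabla h_j(\varrho_j)$ is the gradient of a compactly supported Lipschitz function, so it is orthogonal to $v$. By (2.5), it follows that
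$$\dot{\mathcal D}_j=s_j\int f_j\,v\cdot\nabla h_j(\varrho_j)+O(t^{-\infty}).$$

By (2.6) we have $\partial_tf_j+\operatorname{div}(u^*f_j+v\omega_j)=-\nu_j$. The measure $\nu_j$ has mass zero and total variation $O(t^{-\infty})$. We test this equation with $\phi_j$. This is justified by mollifying $G$, since $\phi_j$ is bounded in $C^{1,1/2}$. Using $v_j\cdot\nabla\phi_j=0$ and $u^*\cdot\nabla\phi_j=-v_j\cdot\nabla\psi^*$, we get
$$\dot{\mathcal Q}_j=-\int f_j\,v_j\cdot\nabla\psi^*+\int\omega_j\,v^j\cdot\nabla\phi_j+O(t^{-\infty}).$$

The terms containing $v^j$ are $O(\mathcal H/t)$. This follows from (5.2), (5.3) and the bound $\|\nabla\phi_j\|_{L^1(Z_j+B_3)}\le C\|f_j\|_1$. Also $\int f_jv_j=0$, because the Biot–Savart kernel is odd. Hence
$$\dot{\mathcal D}_j-\dot{\mathcal Q}_j=\int f_j\,v_j\cdot\nabla\big[s_jh_j(\varrho_j)+\Psi_j(x-Z_j)\big]+O(\mathcal H/t)+O(t^{-\infty}).\tag{5.4}$$

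**Step 3: the self-interaction term.** At $x=Z_j+\gamma_j(y)$, the bracket in (5.4) equals $r^2(\mathcal S_j(p_j)-\mathcal S_j(0)+\mathcal T_j)$. By (2.7), its gradient is at most $Ct^{-2}|x-Z_j|$. Placing the origin at $Z_j$, we bound the integral in (5.4) by
$$Ct^{-2}\iint\frac{|x|}{|x-x'|}\,|f_j(x)|\,|f_j(x')|\,dx\,dx'.$$
Let $\vartheta\in[0,\pi]$ be the angle between $x$ and $x'$. Then $|x|/|x-x'|\le\pi/\vartheta$.

By Young's inequality on $\mathbb T$ and (4.1), the region $\vartheta\ge e^{-t}$ contributes at most $Ct\,\mathcal D_j$ to the double integral. In the remaining region, for each $x$ the point $x'$ lies in a set of area at most $Ce^{-t}$. Since $f_j$ is bounded, this region contributes at most $Ce^{-t/2}$. So the integral in (5.4) is $O(\mathcal H/t)+O(t^{-\infty})$.

**Step 4: the first moments.** Let $u^{*j}$ be the velocity generated by $\sum_{k\ne j}\omega_k^*$. The self-interactions of $\omega_j$ and of $\omega_j^*$ do not change their first moments, so
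$$\dot P_j=\int u^{*j}f_j+\int v^j\omega_j+O(t^{-\infty}).$$
Near $Z_j$ we have $|\nabla u^{*j}|\le C/t$, and $f_j$ has mean zero. Thus $|\dot P_j|\le C\mathcal H^{1/2}/t+O(t^{-\infty})$.

**Step 5: conclusion.** We have shown that $|\dot{\mathcal H}|\le C_*\mathcal H/t+C_nt^{-n-1}$ for every $n$, with $C_*$ independent of $n$. Since $\mathcal H(T)=0$, for $n>C_*$ we obtain
$$\mathcal H(t)\le C_n\int_t^T(\tau/t)^{C_*}\tau^{-n-1}\,d\tau\le C_n't^{-n}.\tag{5.5}$$
So $\|f_j\|_1=O(t^{-\infty})$, and $\|v_j\|_\infty\le C\|f_j\|_1^{1/2}\|f_j\|_\infty^{1/2}=O(t^{-\infty})$. For large $t_0$ this gives $\|v\|_\infty\le\frac12t^{-2}$ on $[t_1,T]$. By continuity, $t_1=t_0$. ∎

**Proof of Theorem 1(a) and (b).** The velocities $u^T$ are bounded and equicontinuous in $(x,t)$. Along a sequence $T\to\infty$ they converge locally uniformly, and each $\omega_j^T(t)$ converges weakly-$*$ for every $t$. The limit $\omega=\sum_j\omega_j$ is a Yudovich solution, and its pieces are transported by its flow. Put $w_j=\omega_j(Z_j+\cdot)$. Part (a) is Lemma 3.1.

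Integrate (5.1) against $\mu_j$ and use $\varrho_j=|x-Z_j|+O(1/t)$. This gives the two-sided bound in (b) for $\omega_j^T$. That bound, the sign of $\omega_j^T$, and Proposition 5.1 all pass to the weak limit.

The distribution function of $w_j(t)$ is independent of $t$, and $w_j(t)\to W_j$ in $L^1$. So $w_j$ is a rearrangement of $W_j$.

If $W_j$ is continuous, then $w_j(t)\to W_j$ in $L^\infty$. At any fixed time, $\omega_j$ is the composition of $\omega_j(t)$ with a measure-preserving homeomorphism. Letting $t\to\infty$ shows that it is a uniform limit of continuous functions. ∎

## 6. Regularity

It suffices to prove the bounds in (c) and (d) for $\omega_j=\omega_j^T$, uniformly for large $T$. Each vortex can be treated separately. Indeed, the other vortices generate a harmonic velocity near $Z_j$, and $v^j=O(t^{-\infty})$ in every $C^k(Z_j+B_3)$.

### 6.1. Smooth profiles: proof of (c)

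On $Z_j+B_3$ we have the classical estimates
$$\|\nabla u\|_\infty\le C\log(2+\|\omega_j\|_{C^1}),\qquad\|u\|_{C^{k,1/2}}\le C_k(1+\|\omega_j\|_{C^k}).\tag{6.1}$$
As in the usual proof of global regularity [MB], they imply that $\omega_j$ stays smooth. They also control its $C^k$ norm on a time interval in terms of the length of the interval and the norm at one end.

We next remove the transport by $u^*$. Let $\Phi_t=\Phi_j(Z(t))$ be given by Proposition 2.2. In the coordinates $x=Z_j+\Phi_t(y)$, the field $u^*$ becomes
$$b=(D\Phi_t)^{-1}\big[u^*(Z_j+\Phi_t)-\dot Z_j-\partial_t\Phi_t\big].$$
This field is divergence free and bounded in every $C^k(\bar B_2)$. Write $b=\nabla^\perp\Upsilon$.

By (2.5), $\partial_\theta\Upsilon=y\cdot b=O(t^{-\infty})$ uniformly. By interpolation the same holds in every $C^k$. So $\Upsilon$ is radial up to $O(t^{-\infty})$, and
$$b=iy\,\tilde\Omega(|y|,t)+O(t^{-\infty}),$$
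where $\tilde\Omega$ is bounded in every $C^k(\bar B_2)$. Define
$$Y_t(y)=Z_j+\Phi_t\Big(y\exp\Big(i\int_{t_0}^t\tilde\Omega(|y|,\tau)\,d\tau\Big)\Big).$$
The derivatives of order $k\ge1$ of $Y_t$ and $Y_t^{-1}$ are $O(t^k)$. Moreover $\omega_j^*\circ Y_t=W_j$, and $\partial_tY_t=u^*\circ Y_t+O(t^{-\infty})$ in every $C^k$.

Therefore $g=\omega_j\circ Y_t$, which is supported in $B_{3/2}$, solves
$$\partial_tg+\tilde b\cdot\nabla g=0,\qquad g(T)=W_j,\qquad\tilde b=(DY_t)^{-1}\,v\circ Y_t+O(t^{-\infty}).$$

Fix $k\ge1$. As long as $\|g\|_{C^k}\le2\|W_j\|_{C^k}$, the norm $\|\omega_j\|_{C^k}$ is bounded by a power of $t$. By (6.1), so is $\|v\|_{C^{k,1/2}(Z_j+B_3)}$. Interpolation with $\|v\|_\infty=O(t^{-\infty})$ gives $\|\tilde b\|_{C^k}=O(t^{-\infty})$. The transport estimate
$$\|g(t)\|_{C^k}\le\|W_j\|_{C^k}\exp\Big(C_k\int_t^T\|\tilde b\|_{C^k}\,d\tau\Big)$$
then closes the bootstrap for $t\ge T_k$, where $T_k$ is independent of $t_0$ and $T$. If $t_0<T_k$, we cover the bounded interval $[t_0,T_k]$ by (6.1).

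Thus every norm $\|f_j\|_{C^k}$ is bounded by a power of $t$. Interpolation with $\|f_j\|_1=O(t^{-\infty})$ shows that $f_j=O(t^{-\infty})$ in every $C^k$. Since $\|W_j\circ\Phi_t^{-1}-W_j\|_{C^k}\le C_k/t$, part (c) follows. ∎

### 6.2. Patches: proof of (d)

The radius only affects the notation, so let $W_j=\varpi1_{[0,1)}$. For a curve $X(\theta)$ near the unit circle, let $V(X)$ be the conjugate velocity that the enclosed patch induces on $X$.

**Lemma 6.1.** *There is $c>0$ such that, for each $k\ge3$, the map $V$ is smooth from $\{X\in H^k(\mathbb T):\|X-e^{i\theta}\|_{H^3}<c\}$ to $H^k$. On this set $\|V(X)\|_{H^k}\le C_k\|X\|_{H^k}$.*

*Proof.* Let $\Delta X=(X(\theta')-X(\theta))/(e^{i\theta'}-e^{i\theta})$. Fourier series show that $\Delta:H^k(\mathbb T)\to H^{k-1}(\mathbb T^2)$ is bounded. In particular $\Delta X$ is uniformly close to $1$.

Integration by parts gives
$$\mathcal C_X\varphi(\theta):=\mathrm{p.v.}\!\int\frac{\varphi(\theta')X_\theta(\theta')}{X(\theta')-X(\theta)}\,d\theta'=\mathcal C_0\varphi(\theta)-\int\log(\Delta X)\,\varphi_\theta(\theta')\,d\theta'.$$
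Here $\mathcal C_0$, the Cauchy integral on the unit circle, is a bounded Fourier multiplier. Differentiating the contour formula $u(x)=-\frac\varpi{2\pi}\oint\log|x-x'|\,dx'$ along the curve gives
$$\partial_\theta V=\frac\varpi{4\pi}\Big[X_\theta\;\mathcal C_X\big(\overline{X_\theta}/X_\theta\big)-i\pi\overline{X_\theta}\Big].$$
The standard product and composition estimates in $H^{k-1}(\mathbb T)$ and $H^{k-1}(\mathbb T^2)$ prove both claims for $\partial_\theta V\in H^{k-1}$. For the mean of $V$, use (2.2) and the identity $\kappa(X(\theta')-X(\theta))=\kappa(e^{i\theta'}-e^{i\theta})\,\kappa(\Delta X)$. ∎

By the lemma, the Lagrangian contour equation is an ordinary differential equation in $H^k$ near the circle. By Yudovich uniqueness it describes the boundary of $\omega_j$. So this boundary keeps the form $Z_j+X$, with $X=e^{i\theta}\sqrt{1+2q(\theta,t)}$, as long as $q$ stays small in $H^3$. Higher regularity persists as long as the corresponding norm stays bounded.

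The graph equation is $\partial_tq=\operatorname{Im}\big(\overline{(u-\dot Z_j)}\,X_\theta\big)$, and $X_\theta=X\big(i+q_\theta/(1+2q)\big)$. It therefore has the form
$$\partial_tq=\mathsf A(q,t)+\mathsf B(q,t)\,q_\theta,\qquad\mathsf A=\mathsf A_0(q)+\mathsf A_1(q,t),\qquad\mathsf B=\mathsf B_0(q)+\mathsf B_1(q,t).\tag{6.2}$$
The maps $\mathsf A_0,\mathsf B_0:H^k\to H^k$ come from $V$ and are smooth. The maps $\mathsf A_1,\mathsf B_1$ come from $u^{*j}+v^j-\dot Z_j$, which is $O(1/t)$ in every $C^k(Z_j+B_2)$. So they and their $q$-derivatives are $O(1/t)$ on bounded sets of $H^k$.

By (2.1), the linear part $L=D\mathsf A_0(0)+\mathsf B_0(0)\partial_\theta$ is Kelvin's multiplier $\frac{i\varpi}2(\operatorname{sgn}n-n)$. It is skew-adjoint on every $H^k$.

The function $q^*=p_j|_{r=1}$ is $O(1/t)$ in every $H^k$, and it solves (6.2) up to $O(t^{-\infty})$. Put $d=q-q^*$, so that $d(T)=0$. For large $t$, and as long as $\|d\|_{H^k}\le1/t$,
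$$\partial_td=Ld+\mathsf b\,d_\theta+\mathsf R,\qquad\|\mathsf b\|_{H^k}\le\frac{C_k}t,\qquad\|\mathsf R\|_{H^k}\le\frac{C_k}t\|d\|_{H^k}+O(t^{-\infty}),$$
where $\mathsf b=\mathsf B(q,t)-\mathsf B_0(0)$. We use the commutator estimate
$$|\langle\mathsf b\,d_\theta,d\rangle_{H^k}|\le C_k\big(\|\mathsf b\|_{H^2}\|d\|_{H^k}+\|\mathsf b\|_{H^k}\|d\|_{H^2}\big)\|d\|_{H^k}.\tag{6.3}$$
It gives $|\frac d{dt}\|d\|_{H^k}^2|\le C_kt^{-1}\|d\|_{H^k}^2+O(t^{-\infty})$. As in (5.5), we conclude that $\|d\|_{H^k}=O(t^{-\infty})$. This closes the bootstrap for $t\ge T_k$, where $T_k$ is independent of $t_0$ and $T$.

Require $t_0\ge T_3$, so that $q$ is small in $H^3$ on all of $[t_0,T]$. The linear bound in Lemma 6.1, with (6.2) and (6.3), then gives
$$\Big|\frac d{dt}\|q\|_{H^k}^2\Big|\le C_k\big(1+\|q\|_{H^k}^2\big).$$
This covers the bounded interval $[t_0,T_k]$. Hence $\|q\|_{H^k}\le C_k/t$ throughout, which proves (d). The proof of Theorem 1 is complete. ∎

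## 7. The rate $1/t$ is optimal

**Proposition 7.1.** *Suppose that $\sum_{k\ne j}m_k(a_j-a_k)^{-2}\ne0$ for some index $j$. Fix $\varepsilon$. Consider any Yudovich solution of the form (1.2) in which $z=\xi+o(\sqrt t)$ and the $w_k$ have masses $m_k$ and uniformly bounded supports. Then*
$$\limsup_{t\to\infty}\;t\,\|w_j-W_j\|_{L^1}>0.$$
*If $N=3$, such an index $j$ always exists.*

*Proof.* Suppose that $\|w_j-W_j\|_1=o(1/t)$. For large $t$, let $\omega_j$ be the $j$-th vortex and $c(t)$ its centre of mass. Let $u^j$ be the velocity of the other vortices. The complex moment $I=\int(x-c)^2\omega_j$ is $o(1/t)$, and
$$\dot I=\frac i{2\pi}\iint\frac{(x-x')^2}{|x-x'|^2}\,\omega_j(x)\,\omega_j(x')+2\int(x-c)\big(u^j(x)-u^j(c)\big)\,\omega_j.$$
The first kernel is bounded, and the first term vanishes for radial vorticity. So that term is $o(1/t)$.

On the support of $\omega_j$ we have
$$u^j(x)-u^j(c)=\overline{S(t)(x-c)}+o(1/t),\qquad S=-\frac1{2\pi i}\sum_{k\ne j}\frac{m_k}{(\xi_j-\xi_k)^2}.$$
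Hence $\dot I=2\varepsilon^2\,\bar S\int|y|^2W_j+o(1/t)$. Since $\dot S=O(t^{-2})$, integration over $[t,t+1]$ gives $S(t)=o(1/t)$. This contradicts the hypothesis.

For $N=3$, put $b_{jk}=m_jm_k(a_j-a_k)^{-2}\ne0$. If no suitable index existed, we would have $b_{12}+b_{13}=b_{12}+b_{23}=b_{13}+b_{23}=0$. This forces every $b_{jk}$ to vanish, which is impossible. ∎
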